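\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{natbib,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\bar\partial}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\osc}{osc}

\title{On Liouville theorems for the zero set\\ of a Gaussian entire function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\citet{ArDa18} have shown that a supercritical percolation cluster carries exactly as many harmonic functions of polynomial growth as Euclidean space. We settle the corresponding problem for the zero set $Z$ of the Gaussian entire function on $\C^n$, $n\geq2$. This random minimal submanifold has too much volume for the Liouville theorems of Colding and Minicozzi to apply. We obtain three almost sure results. Holomorphic functions of polynomial growth on $Z$ are polynomials. For every growth exponent, the harmonic functions on $Z$ form a space of the same dimension as on $\R^{2n}$, although $Z$ has real dimension $2n-2$. Finally, Brownian motion on $Z$ is transient and satisfies a quenched invariance principle with diffusivity $(n-1)/n$. The main tool is a Poincar\'e inequality on $Z$, which we derive from a residue formula.
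\end{abstract}

\section{Introduction}
Liouville theorems describe the harmonic or holomorphic functions of slow growth on a noncompact space. On a minimal submanifold with Euclidean volume growth, the harmonic functions of a given polynomial growth form a finite-dimensional space \citep{CoMi98}. On an irreducible analytic set with nearly Euclidean volume growth, bounded holomorphic functions are constant \citep{SiWo81}. The zero set of a transcendental entire function usually has much more volume. Results are then known when the equation has a special structure. For instance, \citet{Dem79} proved that holomorphic functions of polynomial growth on the curve $e^x+e^y=1$ are polynomials, and periodic hypersurfaces fall within the theory of abelian coverings \citep{KuPi07}.

It is natural to ask what happens for a \emph{typical} equation. The standard model is the Gaussian entire function $F$ on $\C^n$. Its zero set $Z$ is the local limit of random projective hypersurfaces of large degree \citep{BSZ00}, and its law is invariant under translations. The question is thus also one about random media. In that setting, \citet{BDKY15} determined the harmonic functions of linear growth on the supercritical percolation cluster and asked about higher orders, a problem solved by \citet{ArDa18}. Liouville theorems of all orders are also known for uniformly elliptic operators with periodic or random coefficients \citep{AvLi89,FiOt16,AKM19}.

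These theorems do not cover $Z$, and we know of no earlier work that poses or treats the problem for this model. Seen from $\C^n$, the Laplacian of $Z$ lives on a set of codimension two and is degenerate at every point. Moreover, $Z$ has thin necks wherever $F$ has a small critical value, and the analyticity of $F$ rules out a finite range of dependence.

Our main result is Proposition~\ref{p:main}. Almost surely, for every integer $d\geq0$, the real harmonic functions on $Z$ that are $O(|z|^d)$ form a space of dimension
\begin{equation}\label{e:dim}
\binom{2n+d-1}{d}+\binom{2n+d-2}{d-1},
\end{equation}
as on $\R^{2n}$. Each of them is a harmonic polynomial up to a term of lower order. We also identify the holomorphic functions of moderate growth on $Z$, and the scaling limit of its Brownian motion.

The argument starts from the residue of $1/F$, a measure on $Z$ with Gaussian decay. Because $n\geq2$, this decay yields an essentially local operator that extends functions from $Z$ to $\C^n$ and controls their $\db$-derivative. Extension by residues and weighted kernels is a classical idea \citep{BeAn82,Ber83}. We apply it to functions that are not holomorphic, and obtain a Poincar\'e inequality on $Z$. Combined with the Poincar\'e--Lelong formula, this inequality shows that harmonic functions on $Z$ are close to Euclidean ones. The last step is the iteration over scales of \citet{AvLi89}, in the form given by \citet[Chapter~3]{AKM19}.

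Section~\ref{s:prelim} gathers the geometric background and the only probabilistic estimates on $F$ that we need. Holomorphic functions are the subject of Section~\ref{s:holo}, and harmonic functions that of Section~\ref{s:harm}. Section~\ref{s:bm} draws the consequences for Brownian motion.

\section{Gaussian entire functions and their zero sets}\label{s:prelim}
Throughout, $n\geq2$. We write $z\cdot w=\sum_jz_jw_j$ and $\jp z=1+|z|$. The open ball of center $x$ and radius $r$ in $\C^n$ is $B(x,r)$, and $B_R=B(0,R)$. Constants $c,C>0$ may change from line to line and depend on the realization of $F$.

\subsection{The Gaussian entire function}
Let $(\xi_\gamma)_{\gamma\in\mathbb N^n}$ be independent standard complex Gaussians, and set
$$
F(z)=\sum_\gamma\xi_\gamma\frac{z^\gamma}{\sqrt{\gamma!}},\qquad Z=\{F=0\}.
$$
The covariance of $F$ is $e^{z\cdot\bar w}$. Hence, for each $x\in\C^n$,
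\begin{equation}\label{e:shift}
F_x(y)=F(x+y)\,e^{-y\cdot\bar x-|x|^2/2}
\end{equation}
has the same law as $F$. Note that $|F_x(y)|e^{-|y|^2/2}=|F(x+y)|e^{-|x+y|^2/2}$.

\begin{rk}
The short-time Fourier transform of complex white noise on $\R^n$, with a Gaussian window, is $F$ up to a linear change of variables and a nonvanishing factor. This is shown for $n=1$ by \citet{BFC20}, whose Hermite expansion tensorizes. Adding a signal in $L^2(\R^n)$ shifts $(\xi_\gamma)$ by a square-summable sequence, which preserves null events. All our results therefore apply to the zeros of the spectrogram of a noisy image.
\end{rk}

\subsection{Calculus on the zero set}\label{s:calculus}
By Sard's theorem applied to $F-\xi_0$, the gradient $\partial F=(\partial_jF)_j$ almost surely does not vanish on $Z$. Thus $Z$ is a smooth complex hypersurface. Let $\sigma$ be its area measure, and $\nabla_Z$, $\db_Z$, $\Delta_Z$ its gradient, Cauchy--Riemann operator and Laplacian. Put
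$$
U(z)=\log|F(z)|^2-|z|^2,\qquad 
\nu_{jk}=\frac{\partial_jF\,\overline{\partial_kF}}{|\partial F|^2},\qquad
\kappa(z)=\frac{e^{|z|^2/2}}{|\partial F(z)|},
$$
the last two being defined on $Z$. Pulling back the identity $\db(1/\zeta)=\pi\delta_0$ by $F$ gives the residue measures
\begin{equation}\label{e:residue}
\tau_j:=\db_j(1/F)=\pi\,\overline{\partial_jF}\,|\partial F|^{-2}\,\sigma.
\end{equation}
Multiplying $\tau_k$ by $\partial_jF$ gives the Poincar\'e--Lelong formula, which we write as
\begin{equation}\label{e:PL}
\pi\,\nu_{jk}\,\sigma=\delta_{jk}+\partial_j\db_kU
\end{equation}
in the sense of distributions. For $\varphi$ smooth on $\C^n$, the Laplacian on $Z$ is four times the trace of the Levi form on the tangent space:
\begin{equation}\label{e:laplace}
\Delta_Z\varphi=4\sum_{j,k}(\delta_{jk}-\nu_{kj})\,\partial_j\db_k\varphi .
\end{equation}
In particular, affine functions are harmonic on $Z$, and $\Delta_Z|z-x|^2=4(n-1)$.

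We use two classical properties of minimal submanifolds, see \citet[Chapter~1]{CoMi11}. For any $w\in\C^n$, the ratio $\sigma(B(w,r))/r^{2n-2}$ is nondecreasing in $r$. For $x\in Z$ and $v\geq0$ continuous and subharmonic on $Z\cap B(x,1)$,
\begin{equation}\label{e:unitmean}
v(x)\leq C\int_{B(x,1)}v\,d\sigma,
\end{equation}
where $C$ depends only on $n$.

\subsection{Almost sure estimates}
\begin{prop}\label{p:as}
Almost surely, for every $\varepsilon>0$ there is $C$ such that, for all $w\in\C^n$,
$$
|F(w)|e^{-|w|^2/2}\leq C\jp w^\varepsilon,\qquad
\int_{B(w,1)}|U|\leq C\jp w^\varepsilon,\qquad
\int_{B(w,1)}\kappa^{2n+1}d\sigma\leq C\jp w^{2n+\varepsilon}.
$$
\end{prop}
\begin{proof}
Each unit ball lies in some $D_x=B(x,2n)$ with $x\in\mathbb Z^{2n}$. By \eqref{e:shift}, the laws of
$$
\sup_{D_x}|F|e^{-|\cdot|^2/2},\qquad \int_{D_x}|U|,\qquad \int_{D_x}\kappa^{2n+1}d\sigma
$$
do not depend on $x$. The first variable has moments of all orders, as one sees from the series. So does the second, since each $U(z)$ is the logarithm of a unit exponential variable. For the third, we integrate first over $\xi_0$, whose density is at most $1/\pi$ and on which $\partial F$ does not depend. The coarea formula gives
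$$
\mathbb E\int_{D_0}|\partial F|^{-2n-1}d\sigma\leq\frac1\pi\int_{D_0}\mathbb E|\partial F(z)|^{1-2n}\,dz .
$$
This is finite, because $\partial F(z)$ is a nondegenerate Gaussian vector in $\R^{2n}$. Markov's inequality and the Borel--Cantelli lemma conclude the proof.
\end{proof}

We now fix a realization for which $Z$ is smooth and Proposition~\ref{p:as} holds. Our analysis on $Z$ is deterministic from here on. Set
$$
\theta=\frac1{30n},\qquad K_a(y)=|y|^{a-2n}e^{-|y|}.
$$
The letter $R$ denotes a large radius. We write $A\lesssim A'$ if, for every $\varepsilon>0$, we have $A\leq C_\varepsilon R^\varepsilon A'$. We record four consequences of Proposition~\ref{p:as}, in which $\varepsilon\in(0,1)$ is arbitrary.

First, we test the trace of \eqref{e:PL} against a bump function and use the monotonicity of the area ratio. This gives
\begin{equation}\label{e:area}
\sigma(B(w,r))\leq C\jp w^\varepsilon r^{2n-2},\qquad r\leq1 .
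\end{equation}
Second, for $z\in Z$ and $w\in\C^n$,
\begin{equation}\label{e:vanish}
|F(w)|e^{-|w|^2/2}\leq C\jp z^\varepsilon|w-z| .
\end{equation}
For $|w-z|\leq1$ this is Cauchy's estimate for $F_z$, which vanishes at $0$. For $|w-z|>1$ it follows from $\jp w\leq\jp z\jp{w-z}$.

Third,
\begin{equation}\label{e:kappa}
\int_{B(w,1)}\kappa\,d\sigma\leq C\jp w^{1-10\theta},\qquad
\sup_w\int_{B_R}K_{4-1/n}(w-z)\,\kappa(z)^2d\sigma(z)\leq CR^{2-20\theta}.
\end{equation}
Both bounds follow from H\"older's inequality on unit balls, since $2n/(2n+1)<1-10\theta$. For the second one, the kernel is raised to the power $(2n+1)/(2n-1)$. It remains integrable by \eqref{e:area}, because
$$
\Big(2n-4+\frac1n\Big)\frac{2n+1}{2n-1}<2n-2,
$$
and its exponential decay lets us sum over unit balls.

Finally, fix a smooth probability density $\rho$ supported in $B_1$, and let
$$
\ell=R^{2\theta},\qquad \rho_\ell=\ell^{-2n}\rho(\cdot/\ell).
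$$
Convolving \eqref{e:PL} with $\rho_\ell$ yields
\begin{equation}\label{e:equi}
\sup_{B_{2R}}\big|\pi\rho_\ell*(\nu_{jk}\sigma)-\delta_{jk}\big|\lesssim\ell^{-2}=R^{-4\theta}.
\end{equation}
For large $R$, the function $\rho_\ell*\sigma$ is therefore close to $n/\pi$ on $B_{2R}$. Hence every point of $B_{2R}$ is within distance $\ell$ of $Z$, and $\sigma(B(x,r))\leq Cr^{2n}$ whenever $B(x,r)\subset B_R$ and $r\geq\ell$. Since $\ell=o(R)$, every nonzero polynomial $p$ on $\R^{2n}$ also satisfies, for large $R$,
\begin{equation}\label{e:degree}
\sup_{Z\cap B_R}|p|\geq c_pR^{\deg p}.
\end{equation}

\section{Holomorphic functions on the zero set}\label{s:holo}
We construct an operator that extends functions from $Z$ to $\C^n$, and apply it first to holomorphic functions.

\subsection{Definitions}
Let $\Phi(y)=-(n-2)!\,\pi^{-n}|y|^{2-2n}$. Its derivatives
$$
b_j(y)=\partial_j\Phi(y)=(n-1)!\,\pi^{-n}\,\bar y_j|y|^{-2n}
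$$
form the Bochner--Martinelli kernel, and $\sum_j\db_jb_j=\delta_0$. For $t\in(0,1]$ and $v\in C_c^\infty(Z)$, define
$$
E_tv(w)=F(w)\sum_j\int b_j(w-z)\,e^{t\bar w\cdot(z-w)}\,v(z)\,d\tau_j(z),\qquad w\notin Z.
$$

\begin{prop}\label{p:ext}
The function $E_tv$ extends continuously to $\C^n$, and equals $v$ on $Z$. Moreover, $\db E_tv$ is locally bounded, and almost everywhere
\begin{equation}\label{e:extbound}
|E_tv|\leq C\,I_t(|v|),\qquad |\db E_tv|\leq C\,I_t(|\db_Zv|),
\end{equation}
where
$$
I_t(\varphi)(w)=\int K_2(w-z)\,e^{(1-t)(|w|^2-|z|^2)/2}\,\jp z^\varepsilon\kappa(z)\,\varphi(z)\,d\sigma(z).
$$
Here $\varepsilon\in(0,1)$ is arbitrary, and $C$ does not depend on $v$.
\end{prop}
\begin{proof}
Put $m_j=b_j-t\bar y_j\Phi$. We have $\bar y_j\db_k\Phi=y_kb_j$ and $\sum_i\db_i(\bar y_i\Phi)=\Phi$. It follows that
\begin{equation}\label{e:kernel}
\db_kb_j-ty_kb_j=\delta_{jk}\delta_0+\db_km_j-\delta_{jk}\sum_i\db_im_i .
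\end{equation}
Let $T_1,\dots,T_n$ be smooth and compactly supported, and set
$$
u(w)=\sum_j\int b_j(w-z)\,e^{t\bar w\cdot(z-w)}\,T_j(z)\,dz.
$$
Applying $\db_k$ to $u$ replaces $b_j$ by the left-hand side of \eqref{e:kernel}. The exponential is holomorphic in $z$, so an integration by parts gives
\begin{equation}\label{e:homotopy}
\db_ku=T_k+V_k,\qquad V_k(w)=\sum_j\int m_j(w-z)\,e^{t\bar w\cdot(z-w)}\,(\db_kT_j-\db_jT_k)(z)\,dz.
\end{equation}
By mollification, \eqref{e:homotopy} remains true when the $T_j$ and the $\db_kT_j-\db_jT_k$ are compactly supported measures. In that case $u$ and $V=(V_k)$ are locally integrable.

We take $T_j=v\tau_j$, so that $H:=E_tv=Fu$. Extend $v$ smoothly to $\C^n$. Since $\db_k\tau_j=\db_j\tau_k$,
$$
\db_kT_j-\db_jT_k=(\db_kv)\,\tau_j-(\db_jv)\,\tau_k .
$$
By \eqref{e:residue}, the normal component of $\db v$ cancels in this expression. Its total variation is thus at most $C|\db_Zv|\,|\partial F|^{-1}\sigma$. As $FT_k=0$, we get $\db H=FV$. The bounds \eqref{e:extbound} now follow from \eqref{e:vanish}, from $|b_j|+|m_j|\leq C|y|^{1-2n}(1+|y|^2)$, and from the identity
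$$
\frac{|F(w)\,e^{t\bar w\cdot(z-w)}|}{|\partial F(z)|}
=|F(w)|e^{-|w|^2/2}\;\kappa(z)\;e^{(1-t)(|w|^2-|z|^2)/2}\;e^{-t|w-z|^2/2}.
$$

It remains to identify $H$ on $Z$. On compact sets, $|V|\leq C/\operatorname{dist}(\cdot,Z)$ by \eqref{e:area}, while $|F|\leq C\operatorname{dist}(\cdot,Z)$. So $\db H$ is locally bounded. Let $\chi\in C_c^\infty(B_1)$ equal $1$ near $0$. The function $\omega=\delta_0-\sum_j\db_j(\chi b_j)$ is smooth, is supported in $B_1$, and has integral $1$. We have
\begin{equation}\label{e:BM}
H=\omega*H+\sum_j(\chi b_j)*\db_jH,
\end{equation}
so $H$ has a continuous representative. By mollifying $H$, we obtain
$$
\db_ku=\db_k(H/F)=H\tau_k+(\db_kH)/F.
$$
The last term is locally integrable. Comparing singular parts with \eqref{e:homotopy} gives $H\tau_k=v\tau_k$ for all $k$, that is, $H=v$ on $Z$.
\end{proof}

\subsection{Characterizing the holomorphic functions}
\begin{prop}\label{p:holo}
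Let $0\leq a<1$ and $s\geq0$. A holomorphic function $f$ on $Z$ that is $O(\jp z^se^{a|z|^2/2})$ has a unique entire extension that is $O(\jp z^{s+1}e^{a|z|^2/2})$. If $a=0$, this extension is a polynomial of degree at most $s$. In particular, $Z$ is connected.
\end{prop}
\begin{rk}
Uniqueness fails for $a=1$, since $F$ itself extends the zero function.
\end{rk}
\begin{proof}
Let $t=1-a$, and let $\zeta_N$ be smooth cutoffs equal to $1$ on $B_N$ and uniformly bounded in $C^1$. Put $G_N=E_t(\zeta_Nf)$. For $N'>N$, the functions $\db_Z(\zeta_Nf)$ and $(\zeta_{N'}-\zeta_N)f$ vanish on $B_N$. By \eqref{e:extbound}, \eqref{e:kappa} and the exponential decay of $K_2$, the sequence $G_N$ converges locally uniformly, and $\db G_N\to0$. Its limit $G$ is entire and equals $f$ on $Z$.

The same bounds show that the integral of $|G|e^{-a|\cdot|^2/2}$ over $B(w,1)$ is $O(\jp w^{s+1})$. The mean value property of $y\mapsto G(w+y)e^{-ay\cdot\bar w}$ turns this into the claimed pointwise bound.

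If two extensions differ by $D$, then $D/F$ is entire. The value $\log|D/F|^2(w)$ is at most the mean of $\log|D|^2-|\cdot|^2-U$ on $B(w,1)$. By Proposition~\ref{p:as}, this mean tends to $-\infty$ as $|w|\to\infty$. Thus $D=0$.

If $a=0$, then $G$ is a polynomial, of degree at most $s$ by \eqref{e:degree}. Applying this with $s=0$ to the indicator of a connected component shows that $Z$ is connected.
\end{proof}

\section{The case of harmonic functions}\label{s:harm}
A harmonic function on $Z$ need not be the restriction of a harmonic function on $\C^n$. We show that it is close to one at large scales, and then iterate this approximation. The functions on $Z$ considered in this section are real-valued.

\subsection{A Poincar\'e inequality}
Recall that $\ell=R^{2\theta}$. The oscillation of a function $v$ on $Z$ around a point $y\in\C^n$ is defined by
$$
\osc v(y)^2=\ell^{-2n}\inf_{a\in\C}\int_{B(y,\ell)}|v-a|^2d\sigma .
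$$

\begin{prop}\label{p:poincare}
If $v$ is Lipschitz with compact support in $Z\cap B_R$, then
$$
\|\osc v\|_{L^2(\C^n)}\lesssim\ell\,R^{1-10\theta}\,\|\nabla_Zv\|_{L^2(\sigma)} .
$$
\end{prop}
\begin{rk}
The factor $R^{1-10\theta}$ comes from the thin necks of $Z$. All we need is that it is smaller than $R$ by a power, because Caccioppoli's inequality will gain a factor close to $1/R$.
\end{rk}
\begin{proof}
By density we may assume that $v$ is smooth. Let $H=E_1v$ and $D=R^{1-10\theta}\|\nabla_Zv\|_{L^2(\sigma)}$. By \eqref{e:extbound},
$$
|\db H|\lesssim K_2*(\kappa|\nabla_Zv|\sigma).
$$
We have $K_2^2=K_{4-1/n}K_{1/n}$. The Cauchy--Schwarz inequality and \eqref{e:kappa} give
$$
|\db H|^2\lesssim R^{2-20\theta}\,K_{1/n}*(|\nabla_Zv|^2\sigma).
$$
As $K_{1/n}$ is Lebesgue integrable, $\|\db H\|_2\lesssim D$. The function $H$ decays exponentially, so Plancherel's identity yields $\|\nabla H\|_2\lesssim D$.

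We next evaluate \eqref{e:BM} on $Z$, where $H=v$. Since $2n>3$, we have $|\chi b_j|*K_2\leq CK_3$. Using $K_3^2=K_{4-1/n}K_{2+1/n}$, we get in the same way
$$
|v-\omega*H|^2\lesssim R^{2-20\theta}\,K_{2+1/n}*(|\nabla_Zv|^2\sigma)\quad\text{on }Z.
$$
By \eqref{e:area}, $K_{2+1/n}*\sigma\lesssim1$ on $B_R$. Hence $\|v-\omega*H\|_{L^2(\sigma)}\lesssim D$.

Finally, $\osc v$ vanishes outside $B_{2R}$. For $y\in B_{2R}$ we choose $a=H(y)$, and use
$$
|v(z)-H(y)|^2\leq2|v-\omega*H|^2(z)+C\int_{B(z,1)}|H(w)-H(y)|^2dw .
$$
Integrating in $z$ and $y$, and using \eqref{e:area} once more, we obtain
$$
\|\osc v\|_2^2\lesssim D^2+\ell^{-2n}\iint_{|w-y|\leq2\ell}|H(w)-H(y)|^2\,dw\,dy\lesssim\ell^2D^2 .\qedhere
$$
\end{proof}

\subsection{Harmonic functions on $Z$ approximate Euclidean ones}
In the four propositions of this section, $R$ is assumed to be large enough. The threshold and the constants do not depend on the ball $B(x,r)$, nor on the functions $v$ and $g$. We start with an approximation in mean square.

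\begin{prop}\label{p:L2}
Let $B(x,r)\subset B_R$ with $r\geq R^{1-4\theta}$. Let $v$ be locally Lipschitz on $Z\cap B(x,r)$, and either harmonic, or nonnegative and subharmonic. Assume that its norm $N$ in $L^2(B(x,r),\sigma)$ is finite. Then there is a smooth $h$ on $\C^n$, with $\|h\|_2\leq CN$, such that
\begin{equation}\label{e:L2}
\int_{B(x,r/2)}\int\rho_\ell(y-z)\,|v(z)-h(y)|^2\,dy\,d\sigma(z)\leq R^{-6\theta}N^2 .
\end{equation}
On $B(x,r/4)$, the function $h$ is harmonic in the first case and subharmonic in the second.
\end{prop}
\begin{proof}
Let $0\leq\zeta\leq1$ be a cutoff supported in $B(x,r)$, equal to $1$ on $B(x,r/2)$, with $|\nabla\zeta|\leq C/r$. Put $\tilde v=\zeta v$. Testing $\Delta_Zv$ against $\zeta^2v$ gives Caccioppoli's inequality $\|\nabla_Z\tilde v\|_{L^2(\sigma)}\leq CN/r$. By Proposition~\ref{p:poincare},
$$
\|\osc\tilde v\|_2\lesssim\ell R^{1-10\theta}N/r\leq R^{-4\theta}N.
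$$
Consider the local mean $\mu=\rho_\ell*(\tilde v\sigma)/(\rho_\ell*\sigma)$, extended by zero outside $B_{2R}$. The denominator is close to $n/\pi$ on $B_{2R}$. Therefore $\|\mu\|_2\leq CN$ by Jensen's inequality. Since the mean minimizes the quadratic error,
\begin{equation}\label{e:localmean}
\int\rho_\ell(y-z)\,|\tilde v(z)-\mu(y)|^2d\sigma(z)\leq C\osc\tilde v(y)^2 .
\end{equation}
Define the Hermitian matrix fields
$$
A_{jk}=\pi\rho_\ell*\big(\tilde v\,(\delta_{jk}-\nu_{kj})\,\sigma\big),\qquad e_{jk}=A_{jk}-(n-1)\delta_{jk}\,\mu .
$$
In the integral defining $A_{jk}(y)$, write $\tilde v=\mu(y)+(\tilde v-\mu(y))$. Then \eqref{e:equi} and \eqref{e:localmean} give $|e_{jk}|\lesssim R^{-4\theta}|\mu|+\osc\tilde v$. Hence $\|e_{jk}\|_2\lesssim R^{-4\theta}N$.

For $y\in B(x,r/4)$, formula \eqref{e:laplace} shows that
\begin{equation}\label{e:divdiv}
\sum_{j,k}\partial_j\db_kA_{jk}(y)=\frac\pi4\int v\,\Delta_Z[\rho_\ell(y-\cdot)]\,d\sigma .
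\end{equation}
This is zero in the first case, and nonnegative in the second. Let $f$ be the $L^2$ solution on $\C^n$ of
$$
\frac{n-1}4\,\Delta f=\sum_{j,k}\partial_j\db_ke_{jk}.
$$
It is obtained from the $e_{jk}$ by bounded Fourier multipliers. So $f$ is real and smooth, and $\|f\|_2\lesssim R^{-4\theta}N$.

Set $h=\mu+f$. Then $\frac{n-1}4\Delta h$ is the left-hand side of \eqref{e:divdiv}, which gives the last claim. By \eqref{e:localmean}, the left-hand side of \eqref{e:L2} is at most $C\|\osc\tilde v\|_2^2+C\|f\|_2^2\lesssim R^{-8\theta}N^2$.
\end{proof}

The power gained in \eqref{e:L2} allows a truncation argument in the manner of De Giorgi, with finitely many steps. It gives a mean value inequality with the scaling of dimension $2n$.

\begin{prop}\label{p:mean}
Let $x\in Z$ and $B(x,r)\subset B_R$ with $r\geq R^{1-3\theta}$. If $v\geq0$ is locally Lipschitz and subharmonic on $Z\cap B(x,r)$, then
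$$
v(x)^2\leq Cr^{-2n}\int_{B(x,r)}v^2d\sigma .
$$
\end{prop}
\begin{proof}
Take $N$ and $h$ from Proposition~\ref{p:L2}. By subharmonicity, $h\leq a_0:=Cr^{-n}N$ on $B(x,r/8)$. Thus \eqref{e:L2} shows that $v_1=(v-a_0)_+$ has norm at most $R^{-3\theta}N$ in $L^2(B(x,r/16),\sigma)$.

The function $v_1$ is again nonnegative and subharmonic. We can perform this step $J=10n^2$ times, since $16^{-J}r\geq R^{1-4\theta}$ for large $R$. We obtain $a\leq Cr^{-n}N$ such that $(v-a)_+$ has norm at most $R^{-3\theta J}N=R^{-n}N$ in $L^2(B(x,1),\sigma)$. Applying \eqref{e:unitmean} to $(v-a)_+^2$ gives $v(x)\leq a+CR^{-n}N$, as required.
\end{proof}

We can now make the approximation uniform. Set
$$
\alpha=\frac{2\theta}n,\qquad\beta=\frac\alpha4=\frac1{60n^2}.
$$

\begin{prop}\label{p:sup}
Let $B(x,r)\subset B_R$ with $r\geq R^{1-\theta}$, and let $g$ be harmonic on $Z\cap B(x,r)$ with $|g|\leq1$. There is a harmonic function $h$ on $B(x,r/8)$ such that $|\nabla^jh|\leq C_jr^{-j}$ for all $j\geq0$, and
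$$
|g-h|\leq CR^{-\alpha}\quad\text{on }Z\cap B(x,r/32).
$$
\end{prop}
\begin{proof}
Apply Proposition~\ref{p:L2} to $g$, with $N\leq Cr^n$. The bounds on $\nabla^jh$ are the interior estimates for harmonic functions. Together with \eqref{e:L2}, they give
$$
\|g-h\|_{L^2(B(x,r/16),\sigma)}\leq C(R^{-3\theta}+\ell/r)\,r^n\leq CR^{-3\theta}r^n .
$$
Let $x'\in Z\cap B(x,r/32)$ and $r'=rR^{-\theta/n}$. By \eqref{e:laplace}, $|\Delta_Zh|\leq Cr^{-2}$. So, for a suitable constant $C'$, both functions
$$
\big(\pm(g-h)+C'r^{-2}|z-x'|^2\big)_+
$$
are subharmonic on $Z\cap B(x',r')$. Proposition~\ref{p:mean} yields
$$
|g-h|(x')\leq C(r/r')^nR^{-3\theta}+C(r'/r)^2\leq CR^{-\alpha}.\qedhere
$$
\end{proof}

Conversely, harmonic polynomials are close to harmonic functions on $Z$.

\begin{prop}\label{p:converse}
Let $p$ be a homogeneous harmonic polynomial of degree $d$ on $\R^{2n}$. For $R$ large enough, depending on $p$, there is a harmonic function on $Z\cap B_R$ that differs from $p$ by at most $R^{d-\beta}$.
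\end{prop}
\begin{proof}
Let $q=R^{-d}p$. For a suitable constant $C_0$, the functions $q\mp C_0(1-|z|^2/R^2)$ are respectively subharmonic and superharmonic on $Z\cap B_R$. Perron's method provides a harmonic function $g$ between them. It suffices to show that $|g-q|\leq R^{-\beta}$.

Suppose that $m=\sup(g-q)>R^{-\beta}$, and note that $m\leq C_0$. The function
$$
\psi=g-q+\frac{m|z|^2}{2R^2}
$$
extends continuously to the closure of $Z\cap B_R$, and attains its maximum at some $x$. Since $\psi(x)\geq m$, we have $(g-q)(x)\geq m/2$. The upper barrier then forces $B(x,r)\subset B_R$ with $r=cmR$. For large $R$ we have $r\geq R^{1-\theta}$, because $\beta<\theta$.

Let $h$ approximate $g$ on this ball as in Proposition~\ref{p:sup}, and put $\Psi=h-q+m|z|^2/(2R^2)$. The mean of $\Psi$ on the sphere of center $x$ and radius $r/64$ exceeds $\Psi(x)$ by $c'm^3$, for a constant $c'>0$. So $\Psi(y)\geq\Psi(x)+c'm^3$ for some $y$ on this sphere. Choose $z\in Z$ within distance $\ell$ of $y$. As $|\nabla\Psi|\leq C/r$,
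$$
\psi(z)\geq\psi(x)+c'm^3-CR^{-\alpha}-C\ell/r .
$$
Since $m^3>R^{-3\alpha/4}$, this contradicts the choice of $x$ when $R$ is large. The same argument applies to $q-g$.
\end{proof}

\subsection{Characterizing the harmonic functions}
Let $\cP_d$ be the space of real harmonic polynomials of degree at most $d$ on $\R^{2n}$. Its dimension is \eqref{e:dim}.

\begin{prop}[Liouville theorem of all orders]\label{p:main}
Almost surely, there is an injective linear map $p\mapsto\hat p$ from harmonic polynomials on $\R^{2n}$ to harmonic functions on $Z$ with the following properties.
\begin{enumerate}
\item We have $\hat p=p+O(\jp z^{\deg p-\beta})$ on $Z$, and $\hat p=p$ when $p$ is affine.
\item For every real $s\geq0$, the harmonic functions on $Z$ that are $O(\jp z^s)$ are exactly the $\hat p$ with $p\in\cP_{\lfloor s\rfloor}$.
\end{enumerate}
In particular, a harmonic function on $Z$ is constant if it is $o(|z|)$, and affine if it is $o(|z|^2)$.
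\end{prop}
\begin{proof}
Write $M(g,r)=\sup_{Z\cap B_r}|g|$. We construct the map on $\cP_d$ by induction on $d$. On $\cP_1$ it is the restriction to $Z$. Assume that it is defined on $\cP_d$ and satisfies item~1 there.

We say that $q\in\cP_d$ has \emph{size $a$ at scale $R$} if, for each $j$, its coefficients of degree $j$ are at most $aR^{-j}$ in absolute value. By linearity, such a polynomial satisfies, for $R'\geq R\geq1$,
\begin{equation}\label{e:size}
M(\hat q-q,R)\leq CaR^{-\beta},\qquad M(\hat q,R')\leq Ca\,(R'/R)^d .
\end{equation}

\emph{Step 1: a Taylor expansion.} Fix $\gamma\in(d,d+1)$. We claim that there are $C$ and $r_0$ with the following property. If $R\geq r_0$ and $g$ is harmonic on $Z\cap B_R$ with $M(g,R)\leq a$, then some $q\in\cP_d$ of size $Ca$ at scale $R$ satisfies
\begin{equation}\label{e:taylor}
M(g-\hat q,r)\leq Ca\,(r/R)^\gamma,\qquad r_0\leq r\leq R .
\end{equation}
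To see this, approximate $g$ by $h$ using Proposition~\ref{p:sup} on $B_R$. Let $q_0$ be the Taylor polynomial of $h$ of degree $d$ at the origin. It is harmonic, and has size $Ca$ at scale $R$. By \eqref{e:size}, for $\lambda\leq1/32$,
$$
M(g-\hat q_0,\lambda R)\leq Ca\,(R^{-\alpha}+\lambda^{d+1}+R^{-\beta}).
$$
We choose $\lambda$, and then $r_0$, so that the right-hand side is at most $\lambda^\gamma a$ whenever $R\geq r_0$.

We repeat this at the scales $R_i=\lambda^iR$, for as long as $R_i\geq r_0$. This gives polynomials $q_i$ of size $C\lambda^{i\gamma}a$ at scale $R_i$, with
$$
M\Big(g-\sum_{j<i}\hat q_j,\,R_i\Big)\leq\lambda^{i\gamma}a.
$$
Let $q=\sum_iq_i$. Since $\gamma>d$, it has size $Ca$ at scale $R$. Moreover, \eqref{e:size} gives
$$
\sum_{j\geq i}M(\hat q_j,R_i)\leq Ca\sum_{j\geq i}\lambda^{j\gamma}\lambda^{-(j-i)d}\leq C\lambda^{i\gamma}a .
$$
This proves \eqref{e:taylor} for $r=R_i$, and hence for all $r\in[r_0,R]$.

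\emph{Step 2: the next degree.} Let $p$ belong to a basis of the homogeneous harmonic polynomials of degree $d+1$. Put $\eta=d+1-\beta$, and fix $\gamma\in(\eta,d+1)$. For $j\geq j_0$, Proposition~\ref{p:converse} gives $g_j$ harmonic on $Z\cap B_{2^j}$ with $M(g_j-p,2^j)\leq2^{j\eta}$. We take $2^{j_0}\geq r_0$.

Apply Step~1 to $f_j=g_{j+1}-g_j$. We get $q_j\in\cP_d$, of size $C2^{j\eta}$ at scale $2^j$, such that
$$
M(f_j-\hat q_j,2^J)\leq C\,2^{j\eta}\,2^{(J-j)\gamma},\qquad j_0\leq J\leq j.
$$
On $Z\cap B_{2^J}$, define
$$
\hat p=g_J-\sum_{j_0\leq j<J}\hat q_j+\sum_{j\geq J}(f_j-\hat q_j).
$$
Since $\gamma>\eta$, the series converges uniformly, and its sum is at most $C2^{J\eta}$ in absolute value. The definitions for $J$ and $J+1$ agree on $Z\cap B_{2^J}$, so $\hat p$ is a harmonic function on all of $Z$. Since $\eta>d$, \eqref{e:size} gives
$$
\sum_{j<J}M(\hat q_j,2^J)\leq C\sum_{j<J}2^{j\eta}\,2^{(J-j)d}\leq C2^{J\eta}.
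$$
Therefore $M(\hat p-p,2^J)\leq C2^{J\eta}$ for all $J\geq j_0$. Extending the map by linearity completes the induction, and proves item~1.

\emph{Step 3: there are no other harmonic functions.} By item~1 and \eqref{e:degree}, $M(\hat p,R)$ is of exact order $R^{\deg p}$ for $p\neq0$. So the map is injective, and $\hat p=O(\jp z^s)$ if and only if $\deg p\leq s$.

Now let $g=O(\jp z^s)$ be harmonic on $Z$. Take $d=\lfloor s\rfloor$ and $\gamma\in(s,d+1)$. By \eqref{e:taylor}, for each large $R$ there is $q_R\in\cP_d$ with
$$
M(g-\hat q_R,r)\leq Cr^\gamma R^{s-\gamma},\qquad r_0\leq r\leq R.
$$
Hence $\hat q_R\to g$ locally uniformly as $R\to\infty$. The image of $\cP_d$ is finite-dimensional, so it is closed under such limits and contains $g$.
\end{proof}

\section{Brownian motion on the zero set}\label{s:bm}
Let $X$ be the diffusion on $Z$ with generator $\Delta_Z/2$. By \eqref{e:laplace}, it is a local martingale in $\R^{2n}$, and so is $|X_t|^2-2(n-1)t$. It follows that $X$ does not explode, and that its mean exit time from $B_R$ is at most $R^2/(2n-2)$.

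\begin{prop}\label{p:bm}
For almost every $F$, and for every starting point $x\in Z$, the process $X$ is transient. As $\varepsilon\to0$, the process $(\varepsilon X_{t/\varepsilon^2})_{t\geq0}$ converges in law to $\sqrt{(n-1)/n}\,W$, where $W$ is a standard Brownian motion in $\R^{2n}$.
\end{prop}
\begin{rk}
For $n=2$, the set $Z$ is thus a Riemann surface that has a Green function but no nonconstant bounded harmonic function.
\end{rk}
\begin{proof}
Let $G_R$ be the Green function, with pole $x$, of the process killed when it leaves $B_R$. On $Z\cap B_R$, the difference $f=G_{2R}-G_R$ is nonnegative and harmonic. Its integral is at most $CR^2$, by the bound on exit times. Thus $M(f,R/2)\leq CR^2$ by \eqref{e:unitmean}. Two applications of Proposition~\ref{p:mean} give
$$
M(f,R/4)^2\leq CR^{2-2n}M(f,R/2)\leq C,\qquad
M(f,R/8)^2\leq CR^{2-2n}M(f,R/4)\leq CR^{-2}.
$$
Summing over dyadic $R$ shows that $G_R$ has a finite limit away from $x$. This is transience.

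The bracket of $Y^\varepsilon_t=\varepsilon X_{t/\varepsilon^2}$ has trace $2(n-1)t$. By the Burkholder--Davis--Gundy inequalities, the family $(Y^\varepsilon)_{\varepsilon\leq1}$ is tight, and all moments of $\sup_{t\leq T}|Y^\varepsilon_t|$ are bounded uniformly in $\varepsilon$. Let $Y$ be a limit point as $\varepsilon\to0$. Then $Y_0=0$, and both $Y_t$ and $|Y_t|^2-2(n-1)t$ are continuous martingales.

Let $p$ be a harmonic quadratic form. By Proposition~\ref{p:main} and the moment bounds, $\varepsilon^2\hat p(X_{t/\varepsilon^2})$ is a martingale. It differs from $p(Y^\varepsilon_t)$ by at most $C\varepsilon^\beta\jp{Y^\varepsilon_t}^2$. Hence $p(Y_t)$ is a martingale. Every quadratic form is the sum of a harmonic one and a multiple of $|y|^2$, so the real coordinates of $Y$ have brackets $\frac{n-1}n\,\delta_{ij}\,t$. L\'evy's characterization identifies the law of $Y$.
\end{proof}

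\section{Discussion}
We have determined all holomorphic and harmonic functions of polynomial growth on the zero set of the Gaussian entire function, in every dimension $n\geq2$. In both cases the count is that of the ambient space. The randomness of $F$ enters only through the smoothness of $Z$ and Proposition~\ref{p:as}. The conclusions therefore hold for any entire function that has no critical zero and satisfies the three estimates of that proposition.

Several questions are not settled here. We made no attempt to optimize the exponent $\beta$. Our Liouville theorem assumes a growth bound, so it does not decide whether every positive harmonic function on $Z$ is constant. Finally, we expect the same picture for the common zeros of $k<n$ independent copies of $F$, with diffusivity $(n-k)/n$. A proof along our lines would require a version of \eqref{e:homotopy} for forms of higher degree, and a substitute for \eqref{e:PL}.

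\end{document}
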